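\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf Necessary and sufficient conditions for adaptive estimation with an arbitrary metric loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the estimation of a quantity $T(s)$, with values in a metric space, when the unknown parameter $s$ belongs to one of many classes, and we ask which risk bounds a single estimator can achieve on all of them. In the white noise framework we answer this question, up to universal factors in the risk and in the noise level, with no assumption on the classes or on $T$. A risk function is attainable if and only if each of its level sets has a small enough minimax risk and any two level sets satisfy a transport inequality. This yields necessary and sufficient conditions for the existence of optimally adaptive estimators, a problem posed by Lepski. For convex classes and an arbitrary norm, the criterion reduces to an inequality between two points and also applies to density estimation. We deduce a formula for the adaptive rate, show that adaptation costs nothing for all $\LL_p$-losses on every nested family of symmetric, convex, translation invariant classes, and find how the $\LL_\infty$-norm affects the price of adaptation for densities with $\LL_2$-loss. We also prove that the second moment method is sharp, up to a constant factor in the noise level, for testing a point against an arbitrary set.
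\end{abstract}

\noindent{\it Key words and phrases.} Adaptive estimation, model selection, density estimation, constrained risk inequality, tests, modulus of continuity.

\section{Introduction}

We observe a random object whose distribution depends on an unknown $s\in\Theta$ and we want to estimate $T(s)$, where $T$ maps $\Theta$ into a complete separable metric space $(M,d)$. Two frameworks will be considered. In the {\em white noise framework}, $\Theta$ is a subset of a separable Hilbert space $\HH$ with norm $\|\cdot\|$ and the observation is $Y=s+\sigma Z$, where the coordinates of $Z$ in an orthonormal basis are i.i.d.\ standard Gaussian. In the {\em density framework} we observe an $n$-sample with density $s$ with respect to a $\sigma$-finite measure $\mu$. Estimators and tests may be randomized. For $S\subset\Theta$ we set
\[
R(\hT,S)=\sup_{s\in S}\left(\E_s\big[d^2(\hT,T(s))\big]\right)^{1/2}
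\qquad\mbox{and}\qquad R(S)=\inf_{\hT}R(\hT,S),
\]
and we write $R_\sigma$ when the noise level has to be specified.

Given classes $\{S_m,m\in\cM\}$ and positive numbers $r_m$, we want to know whether there is one estimator $\hT$ such that
\begin{equation}
R(\hT,S_m)\le Cr_m\quad\mbox{for all }m\in\cM.
\label{goal}
\end{equation}
The choice $r_m=R(S_m)$ corresponds to {\em optimal adaptation}.

For densities with Hellinger loss, selecting among models only adds a term $\Delta_m/n$ to the squared risk, where $\sum_me^{-\Delta_m}\le1$; see Birg\'e (2006). The reason is that the loss is then the distance which governs the errors of tests. Birg\'e (2014) examined what remains of this theory for the $\LL_2$-loss, which lacks this property, and his selection step produced an extra term $n^{-1}\|s\|_\infty\log\|s\|_\infty$. For other losses the outcome varies. On H\"older classes, optimal adaptation is possible for the uniform norm but not for the value at a point (Lepski, 1990 and 1991). Finding necessary and sufficient conditions for it is presented as an open problem in Lepski (2022).

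\subsection{The example of two points}

The basic obstruction to (\ref{goal}) is elementary. Suppose that $\hT$ has risk at most $x$ at $s$ and at most $y$ at $t$, and that the distribution under $t$ has a density $\Lambda$ with respect to the distribution under $s$. By the triangle and Cauchy--Schwarz inequalities,
\begin{equation}
d(T(s),T(t))\le\E_t\big[d(\hT,T(t))\big]+\E_s\big[\Lambda\,d(\hT,T(s))\big]
\le y+x\big(\E_s[\Lambda^2]\big)^{1/2}.
\label{cri}
\end{equation}
This is a form of the constrained risk inequality of Brown and Low (1996). We have $\E_s[\Lambda^2]=\exp[\|t-s\|^2/\sigma^2]$ for the white noise and $\E_s[\Lambda^2]\le\exp[n\int(t-s)^2s^{-1}d\mu]$ for densities. Thus, if $x$ is much smaller than $y$, two signals at a distance of order $\sigma\sqrt{\log(y/x)}$ must have close values of $T$.

\subsection{Some negative results}\label{neg}

The inequalities (\ref{cri}) and $R(S_m)\le r_m$ do not imply (\ref{goal}) in general, for two different reasons.

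First, a mixture may be much harder to detect than any of its components. This is what drives the adaptive estimation of $\|s\|^2$ in Efromovich and Low (1996). A general criterion must therefore involve priors rather than points.

Second, there may be too many classes with the same risk. Take $\HH=M=\mathbb{R}^N$, $T(s)=s$, the uniform distance $d$, and let $S_m$ be the $m$-th coordinate axis. The union of any two classes has a minimax risk at most $\sqrt2\sigma$, while that of all classes has a minimax risk at least $c\sigma\sqrt{\log N}$ by Fano's lemma. This is a difficulty of ordinary minimax estimation, since all the $r_m$ are equal.

\subsection{About this paper}

We shall prove that, in the white noise framework, nothing else can go wrong. Once the ordinary minimax problems are solved, adaptation is decided by a single inequality between pairs of priors. For convex classes, the priors may be taken to be points.

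Section~\ref{known} reviews earlier work and introduces this inequality. The main theorems are in Section~\ref{main} and their applications in Section~\ref{appl}. The estimators are built in Section~\ref{constr} and the remaining proofs are given in Section~\ref{proofs}.

\section{Model selection and adaptation}\label{known}

\subsection{What is presently known}

General methods give sufficient conditions for (\ref{goal}). They include the method of Lepski (1991), the selection rules of Goldenshluger and Lepski (2014) and Lepski (2018), and the procedures based on tests of Birg\'e (2006, 2014) and Baraud (2021). Their optimality is established for each family of classes by a separate lower bound.

Matching upper and lower bounds are available for a real linear functional and convex classes. Donoho and Liu (1991) related the minimax risk to tests and to a modulus of continuity. Cai and Low (2005) determined the cost of adaptation in white noise through a modulus between two classes, and treated nested families and some others. Our Theorem~\ref{convex} extends this theory to targets with values in any separable Banach space, where the minimax risk itself is no longer given by two points.

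The closest work for vector targets is Juditsky and Nemirovski (2022). For a finite union of convex compact sets they aggregate preliminary estimators by tests of convex hypotheses, an idea that we use. They work at a fixed confidence level and obtain near optimality, up to factors which are logarithmic in the number of sets. Our question concerns expected losses and infinite families, and the presence of logarithmic factors is the point at issue.

Our selection rule is a variant of the T-estimators of Birg\'e (2006) and of the selection theorem for sequences in Birg\'e (2014). It differs from the latter in charging nothing for the rank of a class in a nested family.

\subsection{Some notations}

A {\em prior} on $S$ is a finitely supported probability on $S$. A {\em chain} is a family of classes, of any cardinality, which is totally ordered by inclusion. The letter $C$ denotes a universal constant and $C(a)$ a function of $a$ only; both may change from line to line.

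For two priors $\pi,\nu$ on $\Theta$, let $d(\pi,\nu)$ be the minimum of $d(T(s),T(t))$ for $s$ in the support of $\pi$ and $t$ in that of $\nu$. In the white noise framework, let $V$ be a finite-dimensional subspace of $\HH$ containing both supports and $Z$ a standard Gaussian vector of $V$. We set
\[
W_\sigma(\pi,\nu)=\sup_u\int\E[u(s+\sigma Z)]\,d(\nu-\pi)(s),
\]
where $u$ runs over the $1$-Lipschitz functions on $V$. This does not depend on $V$, since superfluous coordinates can be integrated out. It is the Kantorovich distance between the two Gaussian mixtures, studied for instance by Goldfeld and Greenewald (2020). Taking $u$ linear shows that
\begin{equation}
W_\sigma(\pi,\nu)\ge\left\|\int s\,d\pi(s)-\int t\,d\nu(t)\right\|,
\label{bary}
\end{equation}
with equality for two Dirac masses.

\begin{definition}
Let $S,S'\subset\Theta$ and $x,y>0$. We say that $(S,x)$ and $(S',y)$ are {\em $\sigma$-compatible} if, for all priors $\pi$ on $S$ and $\nu$ on $S'$,
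\begin{equation}
d(\pi,\nu)\le x\vee y+(x\wedge y)\exp\left[\frac{W_\sigma^2(\pi,\nu)}{2\sigma^2}\right].
\label{compat}
\end{equation}
\end{definition}

For Dirac masses this is (\ref{cri}). Compatibility is preserved when $x$ and $y$ increase or the classes decrease. When a family is said to be pairwise compatible, this includes the compatibility of each member with itself.

\section{Main results}\label{main}

\subsection{Arbitrary classes in white noise}

\begin{theorem}\label{pairs}
Consider the white noise framework, with arbitrary $\Theta$ and $T$.

i) If an estimator at noise level $2\sigma$ satisfies $R(\hT,S)\le x$ and $R(\hT,S')\le y$, then $(S,9x)$ and $(S',9y)$ are $\sigma$-compatible.

ii) Let $\cM$ be the disjoint union of sets $\cM_j$, $j\ge1$, such that each $\{S_m,m\in\cM_j\}$ is a chain. Assume that $R_\sigma(S_m)\le r_m$ for all $m$ and that the $(S_m,r_m)$ are pairwise $\sigma$-compatible. Then there is an estimator at noise level $\sigma/6$ such that
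\[
R(\hT,S_m)\le Cjr_m\quad\mbox{for all }j\ge1\mbox{ and }m\in\cM_j.
\]
\end{theorem}

On a chain, therefore, risk bounds which can be achieved two at a time can be achieved all together, with constants that do not depend on the number of classes. Section~\ref{neg} shows that some dependence on $j$ is needed when there are several chains.

An arbitrary family of requirements amounts to one function $r:\Theta\to[0,+\infty]$, namely $r(s)=\inf\{r_m\,|\,s\in S_m\}$. We call $r$ {\em attainable} at noise level $\sigma$ if some estimator satisfies $\E_s[d^2(\hT,T(s))]\le r^2(s)$ for all $s$. Setting $\Theta_x=\{s\,|\,r(s)\le x\}$, we consider two conditions:
\begin{itemize}
\item[$(A_\sigma)$] $R_\sigma(\Theta_x)\le x$ for all $x>0$;
\item[$(B_\sigma)$] $(\Theta_x,x)$ and $(\Theta_y,y)$ are $\sigma$-compatible for all $x,y>0$.
\end{itemize}
The level sets $\Theta_x$ form a chain, so that Theorem~\ref{pairs} immediately gives the description of all attainable risk functions.

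\begin{theorem}\label{profile}
Let $r$ be any function from $\Theta$ to $[0,+\infty]$. If $r$ is attainable at noise level $2\sigma$, then $9r$ satisfies $(A_\sigma)$ and $(B_\sigma)$. Conversely, if $r$ satisfies $(A_\sigma)$ and $(B_\sigma)$, then $Cr$ is attainable at noise level $\sigma/6$.
\end{theorem}

Let us turn to the asymptotic problem. A family $(\hT_\sigma)$ is {\em optimally adaptive} if $R_\sigma(\hT_\sigma,S_m)=O(R_\sigma(S_m))$ as $\sigma\to0$, for each $m$. We assume that the minimax risks are positive and finite and that
\begin{equation}
R_{2\sigma}(S_m)=O(R_\sigma(S_m))\quad\mbox{for each }m,
\label{doubling}
\end{equation}
which holds for all polynomial and logarithmic rates. Given positive constants $C_m$ and $\sigma_m$, let $r_m(\sigma)=C_mR_\sigma(S_m)$ and $\cM(\sigma)=\{m\,|\,\sigma_m\ge\sigma\}$.

\begin{corollary}\label{lepski}
Under (\ref{doubling}), an optimally adaptive estimator exists if and only if the constants $C_m,\sigma_m$ can be chosen so that, for all $\sigma$, the function $s\mapsto\inf\{r_m(\sigma)\,|\,m\in\cM(\sigma),\ s\in S_m\}$ satisfies $(A_\sigma)$ and $(B_\sigma)$.

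If the family is a countable union of chains, in particular if it is nested or countable, such an estimator exists if and only if the constants can be chosen so that, for all $\sigma$, the $(S_m,r_m(\sigma))$, $m\in\cM(\sigma)$, are pairwise $\sigma$-compatible.
\end{corollary}

\begin{proof}
Optimal adaptation means that, for some choice of the constants, the bounds $r_m(\sigma)$, $m\in\cM(\sigma)$, are simultaneously achieved at each noise level $\sigma$. All the conditions involved are preserved when $C_m$ increases and $\sigma_m$ decreases, so we may take $C_m\ge1$. Since $R_\sigma$ is nondecreasing in $\sigma$, (\ref{doubling}) shows that multiplying $\sigma$ by $2$ or $6$ can be absorbed in such a change of constants. It remains to apply Theorem~\ref{profile} for the first statement and Theorem~\ref{pairs} for the second.
\end{proof}

\subsection{Convex classes in both frameworks}

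We now assume that $\Theta$ is convex, $M$ is a separable Banach space and $T$ is affine. No continuity is required of $T$, so that derivatives, deconvolution and other injective linear inverse problems are included. We set
\[
\delta^2(s,t)=\sigma^{-2}\|s-t\|^2\quad\mbox{or}\quad
\delta^2(s,t)=nh^2(s,t)=\frac n2\int\big(\sqrt s-\sqrt t\big)^2d\mu,
\]
according to the framework. Priors are no longer needed and the noise level or sample size is left unchanged.

\begin{theorem}\label{convex}
Let the classes $S_m$ be convex, any two of them having a common point, and let them form chains indexed by $\cM_j$, $j\ge1$. Let $c_j\ge1$ and $\Delta_j\ge0$ satisfy
\begin{equation}
\sum_jc_j^{-3}e^{-\Delta_j}\le2.
\label{kraft}
\end{equation}

i) Assume that $R(S_m)\le r_m$ for all $m$ and that, for all $m\in\cM_j$, $m'\in\cM_{j'}$, $s\in S_m$ and $t\in S_{m'}$,
\begin{equation}
d(T(s),T(t))\le r_m\vee r_{m'}+(r_m\wedge r_{m'})
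\exp\left[\frac{\delta^2(s,t)-\Delta_j-\Delta_{j'}}{2}\right].
\label{two}
\end{equation}
Then, in either framework, there is an estimator with $R(\hT,S_m)\le Cc_jr_m$ for all $j$ and $m\in\cM_j$.

ii) Conversely, assume that some estimator satisfies $R(\hT,S_m)\le r_m$ for all $m$. In the white noise framework, (\ref{two}) holds with $\Delta_j\equiv0$. In the density framework it holds with $\Delta_j\equiv0$ and $4\Gamma r_m$ in place of $r_m$, provided that the classes have a common element $s_0$ and all their elements are bounded by $\Gamma s_0$.
\end{theorem}

The choice $\Delta_j=0$, $c_j=j$ makes the two parts match. In particular, on a chain of convex classes, (\ref{cri}) is the only obstruction to adaptation, whatever the norm. The choice $c_j=1$ gives a model selection theorem with the usual weights. Part i) requires no bound on the densities.

\subsection{Superefficiency at a point}

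There is another case in which the criterion has a closed form, this time for arbitrary $S$ and $T$. Fix $s_0\in\HH$ and set, for a prior $\nu$,
\[
\cE_\sigma(\nu)=\iint\exp\left[\sigma^{-2}\scal{t-s_0}{t'-s_0}\right]d\nu(t)\,d\nu(t').
\]
This is the second moment, under $s_0$, of the likelihood ratio of the mixture.

\begin{theorem}\label{super}
In the white noise framework, let $s_0\in S\subset\Theta$ and $0<x\le y$. If an estimator at noise level $\sigma$ has risk at most $x$ at $s_0$ and at most $y$ on $S$, then
\begin{equation}
R_\sigma(S)\le y\quad\mbox{and}\quad
d(\delta_{s_0},\nu)\le y+x\sqrt{\cE_\sigma(\nu)}\quad\mbox{for all priors $\nu$ on }S,
\label{energy}
\end{equation}
where $\delta_{s_0}$ is the Dirac mass. Conversely, (\ref{energy}) implies that some estimator at noise level $\sigma/48$ has risk at most $Cx$ at $s_0$ and at most $Cy$ on $S$.
\end{theorem}

\subsection{Some remarks}

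The minimax risks are inputs of our criteria. We do not compute them, and Section~\ref{free} shows that adaptation can be established without knowing them. For densities we only treat convex classes, and the converse uses a domination assumption. Finally, the estimators are abstract and no attempt has been made to optimize the constants.

\section{Some applications}\label{appl}

\subsection{A formula for the adaptive rate}

Consider the white noise framework with $L=\log(1/\sigma)\ge1$, a linear map $T$ into a separable Banach space, and convex classes which are symmetric about $0$. Set
\[
\omega_m(\varepsilon)=\sup\{d(T(f),0)\,|\,f\in S_m,\ \|f\|\le\varepsilon\}
\quad\mbox{and}\quad\psi_m=R_\sigma(S_m)+\omega_m\big(\sigma\sqrt L\big).
\]
A class is {\em solid} in an orthonormal basis if it is stable under the multiplication of the coordinates by numbers in $[-1,1]$, as Besov bodies are.

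\begin{corollary}
Let $K\ge1$ and $\sigma^K\le\psi_m\le\sigma^{-K}$ for all $m$. Assume either that the classes form a chain, or that they are solid in a common basis and form at most $\sigma^{-K}$ chains. Then some estimator satisfies $R(\hT,S_m)\le C\sqrt K\psi_m$ for all $m$.

Conversely, if $0<\eta\le1$ and the risk of $\hT$ at $0$ is at most $\sigma^\eta\psi_m$, then $R(\hT,S_m)\ge(\sqrt\eta-\sigma^{\eta/2})\psi_m/2$.
\end{corollary}

Since every class contains $0$, the rate $\psi_m$ must be paid as soon as one wants a polynomially faster rate on any other class. The quantity $\omega_m(\sigma\sqrt L)$ should be compared with the bounds of Donoho, Johnstone, Kerkyacharian and Picard (1995), whose modulus only constrains each coordinate to be of order $\sigma\sqrt L$. Here the constraint bears on the whole Hilbert norm.

\begin{proof}
Let $s\in S_m$, $t\in S_{m'}$, $f=t-s$ and $\delta=\delta(s,t)$. In a chain, $f/2$ belongs to the larger class. In the solid case, split the coordinates according to whether $|t_l|\ge|s_l|$ or not. This gives $f=f'+f''$ with $f'/2\in S_{m'}$, $f''/2\in S_m$ and $\|f'\|\vee\|f''\|\le\|f\|$. Since $\omega_m(a\varepsilon)\le(1\vee a)\omega_m(\varepsilon)$, in both cases
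\[
d(T(s),T(t))\le4(\psi_m\vee\psi_{m'})\big(1\vee\delta L^{-1/2}\big).
\]
Take $c_j=1$, $\Delta_j=KL$ and $r_m=4\sqrt{12K}\psi_m$. Then (\ref{two}) is clear if $\delta^2\le12KL$. Otherwise it follows from
\[
(\psi_m\wedge\psi_{m'})e^{\delta^2/2-KL}\ge(\psi_m\vee\psi_{m'})e^{\delta^2/2-3KL}
\ge(\psi_m\vee\psi_{m'})e^{\delta^2/4}\ge(\psi_m\vee\psi_{m'})\delta,
\]
and Theorem~\ref{convex} applies. For the converse, use (\ref{cri}) at the points $0$ and $\sqrt\eta f$, with $f\in S_m$ and $\|f\|\le\sigma\sqrt L$. We get $R(\hT,S_m)\ge\sqrt\eta\,\omega_m(\sigma\sqrt L)-\sigma^{\eta/2}\psi_m$, to which we add $R(\hT,S_m)\ge R_\sigma(S_m)$.
\end{proof}

\subsection{Translation invariant classes}\label{free}

Optimal adaptation for global losses has been proved for many smoothness scales, each time by computing the rates. It is in fact a consequence of invariance. Let $\mu$ be the uniform probability on a torus of any dimension, $\HH=\LL_2(\mu)$ and $T(s)=s$. Let $M=\LL_p(\mu)$ if $1\le p<\infty$, and let $M$ be the space of continuous functions if $p=\infty$.

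\begin{theorem}\label{invariant}
Let $\{K_m\}$ be any chain of nonempty, convex, symmetric and translation invariant subsets of $M\cap\HH$. In the white noise framework, with $S_m=K_m$, there is an estimator such that
\[
R(\hT,S_m)\le C[R(S_m)+\sigma]\quad\mbox{for all }m.
\]
The same holds in the density framework, with $\sigma=n^{-1/2}$ and $C=C(\Gamma)$, when $S_m$ is the set of densities in $1+K_m$ which are bounded by $\Gamma\ge2$.
\end{theorem}

The constant depends neither on $p$ nor on the dimension. By (\ref{cri}), $\sigma=O(R(S_m))$ as $\sigma\to0$ unless $S_m$ is a single point, so that the estimator is optimally adaptive on all the other classes. This covers nested balls of Besov, Sobolev, bounded variation or mixed smoothness type, with arbitrary moduli of smoothness and with all the limiting cases.

\begin{proof}
We discard the classes of infinite risk and set $\Gamma=2$ in the white noise case. Let $K_m\subset K_{m'}$, $s\in S_m$, $t\in S_{m'}$, $\delta=\delta(s,t)$, $f=(t-s)/2\in K_{m'}$ and $z=\|f\|_p/\sigma$. By Theorem~\ref{convex} it suffices to prove that
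\[
\|f\|_p\le C(\Gamma)\big[R(S_{m'})+\sigma e^{\delta^2/2}\big].
\]
We may therefore assume that $\delta^2\le2\log z$ and that $z$ exceeds a large constant $z_0(\Gamma)$. Densities bounded by $\Gamma$ satisfy
\begin{equation}
\|t-s\|^2=\int\big(\sqrt t-\sqrt s\big)^2\big(\sqrt t+\sqrt s\big)^2d\mu\le8\Gamma h^2(s,t).
\label{hl}
\end{equation}
Hence $\|f\|^2\le4\Gamma\sigma^2\log z$ in both frameworks.

Let $f_x$ be the translate of $f$ by $x$ and $U=\{x\,|\,\|f_x-f\|_p\le\|f\|_p/2\}$, which is a neighborhood of $0$. The average $g=\mu(U)^{-1}\int_Uf_x\,d\mu(x)$ satisfies $\|g-f\|_p\le\|f\|_p/2$ and $\|g\|_p\le\|g\|_\infty\le\|f\|_1/\mu(U)$. Consequently
\[
\mu(U)\le2\|f\|/\|f\|_p\le4z^{-1}\sqrt{\Gamma\log z}\le z^{-1/2}.
\]
Let $s_*=0$ for the white noise, $s_*=1$ for densities, $\lambda=(4\Gamma)^{-1}$ and $s_x=s_*+\lambda f_x$. Then $s_x\in S_{m'}$, because in the density case $\int f\,d\mu=0$ and $|f|\le\Gamma/2$. The likelihood ratio of $s_x$ with respect to $s_*$ has a second moment at most $\exp[\lambda^2\|f\|^2/\sigma^2]\le z^{1/4}$.

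For any $a\in M$, the set of those $x$ such that $\|a-s_x\|_p\le\lambda\|f\|_p/4$ lies in a translate of $U$. By the Cauchy--Schwarz inequality under $\mu\otimes\mathbb{P}_{s_*}$, every estimator then satisfies
\[
\int\mathbb{P}_{s_x}\big[\|\hT-s_x\|_p\le\lambda\|f\|_p/4\big]d\mu(x)
\le\big(z^{1/4}\mu(U)\big)^{1/2}\le z^{-1/8}\le1/2.
\]
It follows that $R(S_{m'})\ge\lambda\|f\|_p/8$, as required.
\end{proof}

\subsection{Density estimation with $\LL_2$-loss}

Let us come back to the setting of Birg\'e (2014), with $T(s)=s$ and $M=\LL_2(\mu)$ separable. When performance is measured against the true minimax risks, the $\LL_\infty$-norm costs at most its logarithm.

\begin{corollary}
For any chain of convex classes of densities bounded by $\Gamma\ge3$, there is an estimator such that, for all $m$,
\[
R^2(\hT,S_m)\le C\left[R^2(S_m)+\frac1n+\left(R^2(S_m)\wedge\frac\Gamma n\right)\log\Gamma\right].
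\]
\end{corollary}

\begin{proof}
Let $S_m\subset S_{m'}$, $s\in S_m$, $t\in S_{m'}$ and $\delta=\delta(s,t)$. Put $u=(s+t)/2$ and $v=u+\lambda(t-s)$ with $\lambda=[4(1\vee\delta)]^{-1}$. Both belong to $S_{m'}$ and $n\int(v-u)^2u^{-1}d\mu\le8\lambda^2\delta^2\le1/2$. By (\ref{cri}) and (\ref{hl}),
\[
\|s-t\|\le12(1\vee\delta)R(S_{m'})\qquad\mbox{and}\qquad\|s-t\|^2\le8\Gamma\delta^2/n.
\]
If $\delta^2\le2\log\Gamma$, this gives $\|s-t\|^2\le C[R^2(S_{m'})\wedge(\Gamma/n)]\log\Gamma$. Otherwise $\Gamma\delta^2\le e^{\delta^2}$ and $\|s-t\|^2\le8e^{\delta^2}/n$. Thus (\ref{two}) holds with $\Delta_1=0$ when $r_m^2$ is the announced bound.
\end{proof}

The logarithm cannot be removed from this statement. On $[0,1]$ let $s_\theta$, $0\le\theta\le1$, be equal to $\Gamma\theta$ on $[0,1/\Gamma]$, to $\Gamma(1-\theta)$ on $(1/\Gamma,2/\Gamma]$ and to $0$ elsewhere. Let $S_0=\{s_{1/2}\}$ and let $S_1$ be the whole family, so that $R(S_0)=0$ and $R^2(S_1)\le\Gamma/(2n)$. For $n\ge\log\Gamma$, (\ref{cri}) with $4n(\theta-1/2)^2=\log\Gamma$ gives
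\[
\sqrt{\Gamma\log\Gamma/(2n)}\le R(\hT,S_1)+\sqrt\Gamma\,R(\hT,S_0).
\]
For large $\Gamma$, a squared risk of order $1/n$ on $S_0$ therefore forces one of order $n^{-1}\Gamma\log\Gamma$ on $S_1$.

\section{The construction of the estimators}\label{constr}

\subsection{Preliminary results}

A test between $A$ and $B$ {\em with errors $(\alpha,\beta)$} is a statistic $\varphi$ with values in $[0,1]$ such that $\E_s[\varphi]\le\alpha$ on $A$ and $\E_t[1-\varphi]\le\beta$ on $B$. We speak of {\em errors $\alpha$} if $\alpha=\beta$. We shall use four classical facts, in which $Z$ is a standard Gaussian vector of a Euclidean space $V$, with distribution $\gamma$.

\begin{itemize}
\item[(F1)] If $u$ is $1$-Lipschitz, then ${\rm Var}\,u(Z)\le1$ and $\mathbb{P}[u(Z)-\E u(Z)\ge x]\le e^{-x^2/2}$ for $x\ge0$ (Massart, 2007, Chapter~3).

\item[(F2)] For a dominated experiment and a compact metric decision space, the randomized decision rules form a compact set for a topology which makes the risk at each parameter lower semicontinuous, for every nonnegative lower semicontinuous loss (Le Cam, 1986; Strasser, 1985).

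\item[(F3)] Given an $n$-sample and two convex sets of densities $A$ and $B$, there is a test between them with errors $\exp[-n\inf_{A\times B}h^2]$ (Le Cam, 1986, Chapter~16; Birg\'e, 1984).

\item[(F4)] Let $Pf(y)=\E[f(cy+\sqrt{1-c^2}Z)]$ with $c=3^{-1/2}$. For a positive integrable $f$, $\int(Pf)^{-1/2}d\gamma\le(\int f^{1/2}d\gamma)^{-1}$. This is the reverse hypercontractive inequality of Borell (1982) with exponents $1/2$ and $-1/2$.
\end{itemize}

Both of our frameworks are dominated. By (F2), $A$ and $B$ can be tested with given errors as soon as all their finite subsets can. In the white noise framework, the projection of $Y$ on the span $V$ of finitely many signals is sufficient for them, so that we may then work in $V$. There is a similar reduction for estimation.

\begin{lemma}\label{finite}
If $R(S')\le x$ for all finite subsets $S'$ of $S$, then $R(S)\le2x$.
\end{lemma}

\begin{proof}
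Let $(a_l)$ be dense in $M$ and $\eta>0$. On the compact space $[0,+\infty]^{\mathbb N}$, the loss $\ell_s(v)=\sup_l|v_l-d(T(s),a_l)|$ is lower semicontinuous. An estimator $\hT$ provides a rule $v=(d(\hT,a_l))_l$ with $\ell_s(v)\le d(\hT,T(s))$. By (F2) and the finite intersection property, some rule $v$ satisfies $\E_s[\ell_s^2(v)]\le(x+\eta)^2$ for all $s\in S$. Choose the first $l$ such that $v_l\le\inf_kv_k+\eta$. Since $\inf_kv_k\le\ell_s(v)$, we have $d(a_l,T(s))\le2\ell_s(v)+\eta$. Let $\eta$ tend to $0$.
\end{proof}

\subsection{Tests and the distance $W_\sigma$}

\begin{lemma}\label{totest}
If $W_\sigma(\pi,\nu)\ge D\ge0$ for all priors $\pi$ on $A$ and $\nu$ on $B$, then at any noise level $\tau\le\sigma$ there is a test between $A$ and $B$ with errors $\exp[-D^2/(8\tau^2)]$.
\end{lemma}

\begin{proof}
We may assume that $A$ and $B$ are finite nonempty subsets of $V$. The $1$-Lipschitz functions vanishing at $0$ form a convex set, compact for locally uniform convergence, on which $u\mapsto\E[u(s+\sigma Z)]$ is affine and continuous. By the minimax theorem, one of them satisfies
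\[
\E[u(t+\sigma Z)]-\E[u(s+\sigma Z)]\ge D\quad\mbox{for all }s\in A,\ t\in B.
\]
The function $v(y)=\E[u(y+\sqrt{\sigma^2-\tau^2}Z)]$ is $1$-Lipschitz and $\E[v(s+\tau Z)]=\E[u(s+\sigma Z)]$. Compare $v(Y)$ with the midpoint of the gap between its expectations on $A$ and on $B$, and apply (F1).
\end{proof}

An adaptive estimator yields a test with one very small error, while the other is merely bounded by a constant. To select among infinitely many classes we need both errors to be small. The next lemma, combined with the previous one, shows that this only costs a constant factor in the noise level.

\begin{lemma}\label{fromtest}
If, at noise level $2\sigma$, there is a test between $A$ and $B$ with errors $(\alpha,1/20)$, where $0<\alpha\le1/20$, then
\[
W_\sigma^2(\pi,\nu)\ge3\sigma^2\log\frac1{8\alpha}\quad\mbox{for all priors $\pi$ on $A$ and $\nu$ on }B.
\]
\end{lemma}

\begin{proof}
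We may assume that $A$ and $B$ are the supports of the priors and that the test $\varphi$ is a function on $V$. Let $\Phi$ be the standard Gaussian distribution function, $\tau=\sqrt3\sigma$ and $\psi(y)=\E[\varphi(y+\tau Z)]$, which lies in $(0,1)$. By the Neyman--Pearson lemma,
\[
\psi(y')\le\Phi\big(\Phi^{-1}(\psi(y))+\|y'-y\|/\tau\big).
\]
Thus $u=\tau\Phi^{-1}(\psi)$ is $1$-Lipschitz, a property of Gaussian smoothing which is familiar from Bakry and Ledoux (1996).

Define $z>0$ by $\Phi(-z)=2\alpha$. For $s\in A$ we have $\E[\psi(s+\sigma Z)]=\E[\varphi(s+2\sigma Z)]\le\alpha$, so that $u(s+\sigma Z)\le-\tau z$ with probability at least $1/2$ by Markov's inequality. A mean and a median differ by at most one standard deviation, hence $\E[u(s+\sigma Z)]\le-\tau z+\sigma$ by (F1). In the same way, for $t\in B$,
\[
\E[u(t+\sigma Z)]\ge\tau\Phi^{-1}(9/10)-\sigma\ge\sigma.
\]
Therefore $W_\sigma(\pi,\nu)\ge\tau z$. Finally, the Cauchy--Schwarz inequality applied to the probability of $[z,+\infty)$ under ${\cal N}(z,1)$ gives $1/4\le\Phi(-z)e^{z^2}$, that is $z^2\ge\log[1/(8\alpha)]$.
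\end{proof}

\subsection{Testing a point against an arbitrary set}

Let $\cE_\sigma(B)$ be the infimum of $\cE_\sigma(\nu)$ over the priors on $B$. By the Cauchy--Schwarz inequality, a test between $\{s_0\}$ and $B$ at noise level $\sigma$ with errors $\alpha\le1/2$ must satisfy $\alpha\ge1/[4\cE_\sigma(B)]$. This is the second moment method, the standard source of lower bounds for signal detection; see Ingster and Suslina (2003). The following converse is of independent interest. A qualitative relative, concerning polynomial moments of $\scal t{t'}$, can be found in Shamov (2016).

\begin{proposition}\label{second}
For any $s_0\in\HH$ and nonempty $B\subset\HH$, there is a test between $\{s_0\}$ and $B$ at noise level $\sigma/\sqrt{12}$ with errors $\sqrt{6/\cE_\sigma(B)}$.
\end{proposition}

\begin{proof}
We may assume that $s_0=0$, $\sigma=\sqrt{12}$ and, since $\cE_\sigma(B)$ increases when $B$ decreases, that $B$ is a finite subset of $V$. Set $e_t(y)=\exp[\scal ty-\|t\|^2/2]$. Choose the prior $\nu$ on $B$ which maximizes
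\[
\rho=\int\sqrt\Lambda\,d\gamma,\quad\mbox{where }\Lambda=\int e_t\,d\nu(t).
\]
Differentiating in the direction of the Dirac mass at $t$ gives
\begin{equation}
\int e_t\Lambda^{-1/2}d\gamma\le\rho\quad\mbox{for all }t\in B.
\label{foc}
\end{equation}
The $\nu$-average of the left-hand side is $\rho$, so equality holds on the support of $\nu$. By Markov's inequality and (\ref{foc}), the indicator of $\{\Lambda>1\}$ is a test with errors $\rho$. It remains to show that $\cE_\sigma(B)\le6\rho^{-2}$.

For $A\subset B$ with $\nu(A)>0$, let $\Lambda_A=\int_Ae_t\,d\nu(t)\le\Lambda$. Then $\int\sqrt{\Lambda_A}\,d\gamma\ge\int\Lambda_A\Lambda^{-1/2}d\gamma=\rho\,\nu(A)$ and, by (F4),
\begin{equation}
\int(P\Lambda_A)^{-1/2}d\gamma\le\frac1{\rho\,\nu(A)}.
\label{rev}
\end{equation}
Note that $Pe_t=e_{ct}$ and define
\[
w(t)=\int e_{ct}\,(P\Lambda)^{-1/2}d\gamma=\int\big[P\Lambda(y+ct)\big]^{-1/2}d\gamma(y).
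\]
For $k\in\mathbb R$ let $A=\{t'\in B\,|\,\scal t{t'}\ge k\}$. Since $e_{ct'}(y+ct)=e_{ct'}(y)\exp[\scal t{t'}/3]$, we have $P\Lambda(y+ct)\ge e^{k/3}P\Lambda_A(y)$. Hence, by (\ref{rev}),
\begin{equation}
w(t)\,\nu\big(\{t'\,|\,\scal t{t'}\ge k\}\big)\le\rho^{-1}e^{-k/6}.
\label{tail}
\end{equation}
On the other hand, Jensen's inequality gives
\[
\int w\,d\nu=\int\sqrt{P\Lambda}\,d\gamma\ge\int P\sqrt\Lambda\,d\gamma=\rho
\quad\mbox{and}\quad
\int w^2d\nu\le\iint\frac{e_{ct}}{P\Lambda}\,d\gamma\,d\nu(t)=1.
\]
The set $G=\{w\ge\rho/2\}$ therefore satisfies $\rho/2\le\int_Gw\,d\nu\le\sqrt{\nu(G)}$. Let $t,t'$ be independent with distribution $\nu(\cdot\,|\,G)$ and $\xi=\exp[\scal t{t'}/12]$. By (\ref{tail}), $\mathbb P[\xi\ge v]\le8\rho^{-4}v^{-2}$ for all $v>0$. Integrating the minimum of this bound and $1$, we get $\cE_\sigma(B)\le\E[\xi]\le2\sqrt8\rho^{-2}\le6\rho^{-2}$.
\end{proof}

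\subsection{A selection theorem}

The next result holds in any statistical framework. We consider classes $U_i$ indexed by a set of pairs $i=(j,k)$ with $j\ge1$ and $k\in\mathbb Z$. We fix $\kappa>0$, set $x_i=\kappa2^k$ and write $U_i(a,r)=\{s\in U_i\,|\,d(T(s),a)\le r\}$.

\begin{proposition}\label{select}
Let $c_j\ge1$ and $\Delta_j\ge0$ satisfy (\ref{kraft}), and let two independent observations be available. Assume that the first one provides estimators $t_i$ with $R(t_i,U_i)<x_i$. Assume that the second one provides, for all $i=(j,k)\ne i'=(j',k')$ and all $a,b\in M$ with $\rho=d(a,b)\ge x_i\vee x_{i'}$, a test between $U_i(a,\rho/4)$ and $U_{i'}(b,\rho/4)$ with errors
\begin{equation}
\left(\frac{x_i\wedge x_{i'}}\rho\right)^6e^{-\Delta_j-\Delta_{j'}}.
\label{errors}
\end{equation}
Then there is an estimator such that $R(\hT,U_i)\le Cc_jx_i$ for all $i=(j,k)$.
\end{proposition}

\begin{proof}
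After a small modification, the $t_i$ take their values in a countable dense subset of $M$. Only countably many tests are then involved, which settles questions of measurability.

Let $w_i=c_jx_i$. For each unordered pair $\{i,i'\}$ with $d(t_i,t_{i'})>w_i\vee w_{i'}$, perform one test with $a=t_i$ and $b=t_{i'}$. We say that $i'$ {\em beats} $i$ if this test decides for the set attached to $i'$. Define
\[
\cD_i=w_i\vee\sup\{d(t_i,t_{i'})\,|\,i'\mbox{ beats }i\}.
\]
Whether or not a pair is tested, $d(t_i,t_{i'})\le\cD_i\vee\cD_{i'}$. Fix an enumeration of the indices. If $\inf_i\cD_i>0$, let $\hT=t_{\hat\imath}$ for the first index such that $\cD_{\hat\imath}\le2\inf_i\cD_i$. Otherwise let $i_l$ be the first index with $\cD_{i_l}\le1/l$; the sequence $(t_{i_l})$ is Cauchy and we let $\hT$ be its limit. In both cases
\begin{equation}
d(\hT,t_i)\le2\cD_i\quad\mbox{for all }i.
\label{close}
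\end{equation}

Let $s\in U_i$ and work conditionally on the first observation. Take $z\ge z_0=w_i\vee4d(t_i,T(s))$. If $\cD_i>z$, then $i$ is beaten by some $i'$ with $\rho=d(t_i,t_{i'})>z\vee w_{i'}$, and for such an $i'$ we have $s\in U_i(t_i,\rho/4)$. By (\ref{errors}),
\[
\mathbb P_s[\cD_i>z]\le\sum_{i'}\frac{x_i^3x_{i'}^3e^{-\Delta_{j'}}}{(z\vee w_{i'})^6}
=\left(\frac{x_i}z\right)^3\sum_{j'}c_{j'}^{-3}e^{-\Delta_{j'}}
\sum_{k'}\left(\frac{z\wedge w_{i'}}{z\vee w_{i'}}\right)^3.
\]
For fixed $j'$, the $w_{i'}$ are distinct terms of a geometric progression of ratio $2$, so the inner sum is at most $16/7$. By (\ref{kraft}), $\mathbb P_s[\cD_i>z]\le5(x_i/z)^3$. The conditional expectation of $\cD_i^2$ is then at most $z_0^2+10x_i^3/z_0\le11z_0^2$. We conclude with (\ref{close}) and an integration with respect to the first observation.
\end{proof}

\section{Proofs}\label{proofs}

In the first two proofs we apply Proposition~\ref{select} to the nonempty sets among
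\[
U_{(j,k)}=\bigcup\{S_m\,|\,m\in\cM_j,\ r_m\le2^k\}.
\]
Because $\cM_j$ indexes a chain, each finite subset of $U_{(j,k)}$ lies in a single $S_m$ with $m\in\cM_j$ and $r_m\le2^k$. Consequently $R(U_{(j,k)})\le2^{k+1}$ by Lemma~\ref{finite}, and these sets, with the numbers $2^k$, inherit (\ref{compat}) or (\ref{two}) from the $(S_m,r_m)$. They are convex if the $S_m$ are. Each $S_m$, $m\in\cM_j$, is contained in a set $U_{(j,k)}$ with $2^k<2r_m$. It is therefore enough to check the assumptions of Proposition~\ref{select} with a universal $\kappa$.

\subsection{Proof of Theorem~\ref{pairs}}

i) Assume that $x\le y$. Let $\pi$ and $\nu$ be priors on $S$ and $S'$, with supports $A$ and $B$, and let $\rho=d(\pi,\nu)$. There is nothing to prove unless $\rho>9y$. Decide for $B$ when $d(\hT,T(A))\ge\rho/2$. By Markov's inequality this test has errors $(4x^2/\rho^2,4y^2/\rho^2)$, both smaller than $1/20$. Lemma~\ref{fromtest} with $\alpha=4x^2/\rho^2$ gives
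\[
\exp\left[\frac{W_\sigma^2(\pi,\nu)}{2\sigma^2}\right]\ge(8\alpha)^{-3/2}\ge(8\alpha)^{-1/2}\ge\frac\rho{9x},
\]
which proves the compatibility.

ii) Two independent observations at noise levels $\sigma$ and $\sigma/5$ have a sufficient statistic at noise level $\sigma/\sqrt{26}\ge\sigma/6$. They can therefore be simulated from our observation. We take $\kappa=4$, $c_j=j$ and $\Delta_j=0$. The estimators $t_i$ exist since $R_\sigma(U_i)\le x_i/2$.

Let $\rho=d(a,b)\ge x_i\vee x_{i'}$ and let $\pi,\nu$ be priors on $U_i(a,\rho/4)$ and $U_{i'}(b,\rho/4)$. By (\ref{compat}),
\[
\frac\rho2\le d(\pi,\nu)\le\frac\rho4+\frac{x_i\wedge x_{i'}}4\exp\left[\frac{W_\sigma^2(\pi,\nu)}{2\sigma^2}\right],
\]
so that $W_\sigma^2(\pi,\nu)\ge2\sigma^2\log[\rho/(x_i\wedge x_{i'})]$. Lemma~\ref{totest} with $\tau=\sigma/5$ provides a test with errors $[(x_i\wedge x_{i'})/\rho]^{25/4}$, and (\ref{errors}) holds. \qed

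\subsection{Proof of Theorem~\ref{convex}}

i) We take $\kappa=192$. The white noise is split into the independent observations $Y\pm\sigma Z'$ at noise level $\sqrt2\sigma$, where $Z'$ is a simulated copy of $Z$. The sample is split into two parts of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$.

Let us first build $t_i$. Fix $s_0\in U_i$. If $Y_1$ is the first Gaussian observation, $s_0+(Y_1-s_0)/\sqrt2$ is an observation at noise level $\sigma$ of $s_0+(s-s_0)/\sqrt2$, which belongs to $U_i$ when $s$ does. Since $T$ is affine, the minimax risk on $U_i$ based on $Y_1$ is at most $\sqrt2R(U_i)$.

For densities we use a randomization similar to the one in Birg\'e (2014). Draw $n$ Bernoulli variables with parameter $1/4$, conditioned on their sum being at most $\lfloor n/2\rfloor$, an event of probability at least $1/2$. Replace the ones by distinct observations from the first subsample and the zeros by independent draws from $s_0$. The distribution of the result is at most twice that of an $n$-sample with density $s_0+(s-s_0)/4\in U_i$. The minimax risk based on the first subsample is thus at most $4\sqrt2R(U_i)$. In both frameworks it is smaller than $x_i$.

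We turn to the tests. Let $\rho=d(a,b)\ge x_i\vee x_{i'}$. The sets $A=U_i(a,\rho/4)$ and $B=U_{i'}(b,\rho/4)$ are convex, and we may assume them nonempty. Let $s\in A$, $t\in B$, $s_0\in U_i\cap U_{i'}$ and
\[
s'=s_0+(s-s_0)/48\in U_i,\qquad t'=s_0+(t-s_0)/48\in U_{i'}.
\]
Then $d(T(s'),T(t'))\ge\rho/96$ and, $\delta^2$ being jointly convex, $\delta^2(s',t')\le\delta^2(s,t)/48$. By (\ref{two}),
\[
\frac\rho{96}\le\frac\rho{192}+\frac{x_i\wedge x_{i'}}{192}
\exp\left[\frac{\delta^2(s,t)}{96}-\frac{\Delta_j+\Delta_{j'}}2\right],
\]
that is $\delta^2(s,t)\ge96\log[\rho/(x_i\wedge x_{i'})]+48(\Delta_j+\Delta_{j'})$. The second observation provides a test between $A$ and $B$ with errors $\exp[-\inf_{A\times B}\delta^2/16]$. This follows from (\ref{bary}) and Lemma~\ref{totest} for the white noise, and from (F3) for densities. Hence (\ref{errors}) holds.

ii) For the white noise this is (\ref{cri}). For densities, assume that $r_m\le r_{m'}$ and let $s\in S_m$, $t\in S_{m'}$. Set $\lambda=(4\Gamma)^{-1}$, $s'=s_0+\lambda(s-s_0)\in S_m$ and $t'=s_0+\lambda(t-s_0)\in S_{m'}$. Since $\Gamma\ge1$, we have $s'\ge\lambda(s+s_0)$ and $(\sqrt s+\sqrt t)^2\le2\Gamma(s+s_0)$. Therefore
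\[
\int\frac{(t'-s')^2}{s'}\,d\mu\le\lambda\int\frac{(t-s)^2}{s+s_0}\,d\mu\le4\lambda\Gamma h^2(s,t)=h^2(s,t).
\]
Applying (\ref{cri}) to $s'$ and $t'$ gives $\lambda\,d(T(s),T(t))\le r_{m'}+r_m\exp[\delta^2(s,t)/2]$. \qed

\subsection{Proof of Theorem~\ref{super}}

For the necessity, integrate the first inequality in (\ref{cri}), with $s=s_0$, with respect to $d\nu(t)$, and then apply the Cauchy--Schwarz inequality.

Assume now (\ref{energy}) and set $\tau=\sigma/8$. Let us show that $(\{s_0\},100x)$ and $(S,100y)$ are $\tau$-compatible. Let $\nu$ be a prior on $S$, with support $B$, such that $\rho=d(\delta_{s_0},\nu)>100y$. Applying (\ref{energy}) to all the priors on $B$, we get $\sqrt{\cE_\sigma(B)}\ge\rho/(2x)$. Since $2\tau\le\sigma/\sqrt{12}$, Proposition~\ref{second} provides a test between $\{s_0\}$ and $B$ at noise level $2\tau$ with errors $\alpha=5x/\rho\le1/20$. By Lemma~\ref{fromtest},
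\[
\exp\left[\frac{W_\tau^2(\delta_{s_0},\nu)}{2\tau^2}\right]\ge\frac1{8\alpha}=\frac\rho{40x},
\]
as required. Moreover $(S,100y)$ is $\tau$-compatible with itself by Theorem~\ref{pairs}\,i), because $R_{2\tau}(S)\le y$, and the same property is trivial for $(\{s_0\},100x)$. Theorem~\ref{pairs}\,ii), applied to the chain $\{s_0\}\subset S$, gives an estimator at noise level $\tau/6=\sigma/48$ with the announced risks. \qed

\section*{References}
{\small\setlength{\parskip}{1mm}

BAKRY, D. and LEDOUX, M. (1996). L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. {\it Invent. Math.} {\bf 123}, 259--281.

BARAUD, Y. (2021). Tests and estimation strategies associated to some loss functions. {\it Probab. Theory Related Fields} {\bf 180}, 799--846.

BIRG\'E, L. (1984). Sur un th\'eor\`eme de minimax et son application aux tests. {\it Probab. Math. Statist.} {\bf 3}, 259--282.

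BIRG\'E, L. (2006). Model selection via testing: an alternative to (penalized) maximum likelihood estimators. {\it Ann. Inst. Henri Poincar\'e Probab. Statist.} {\bf 42}, 273--325.

BIRG\'E, L. (2014). Model selection for density estimation with $\LL_2$-loss. {\it Probab. Theory Related Fields} {\bf 158}, 533--574. arXiv:0808.1416.

BORELL, C. (1982). Positivity improving operators and hypercontractivity. {\it Math. Z.} {\bf 180}, 225--234.

BROWN, L.D. and LOW, M.G. (1996). A constrained risk inequality with applications to nonparametric functional estimation. {\it Ann. Statist.} {\bf 24}, 2524--2535.

CAI, T.T. and LOW, M.G. (2005). On adaptive estimation of linear functionals. {\it Ann. Statist.} {\bf 33}, 2311--2343.

DONOHO, D.L., JOHNSTONE, I.M., KERKYACHARIAN, G. and PICARD, D. (1995). Wavelet shrinkage: asymptopia? {\it J. Roy. Statist. Soc. B} {\bf 57}, 301--369.

DONOHO, D.L. and LIU, R.C. (1991). Geometrizing rates of convergence, II. {\it Ann. Statist.} {\bf 19}, 633--667.

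EFROMOVICH, S. and LOW, M.G. (1996). On optimal adaptive estimation of a quadratic functional. {\it Ann. Statist.} {\bf 24}, 1106--1125.

GOLDENSHLUGER, A. and LEPSKI, O. (2014). On adaptive minimax density estimation on $\mathbb R^d$. {\it Probab. Theory Related Fields} {\bf 159}, 479--543.

GOLDFELD, Z. and GREENEWALD, K. (2020). Gaussian-smoothed optimal transport: metric structure and statistical efficiency. In {\it Proceedings of AISTATS 2020}.

INGSTER, Yu.I. and SUSLINA, I.A. (2003). {\it Nonparametric Goodness-of-Fit Testing under Gaussian Models}. Springer, New York.

JUDITSKY, A. and NEMIROVSKI, A. (2022). Aggregating estimates by convex optimization. {\it Math. Stat. Learn.} {\bf 5}, 55--116.

Le CAM, L.M. (1986). {\it Asymptotic Methods in Statistical Decision Theory}. Springer, New York.

LEPSKI, O.V. (1990). On a problem of adaptive estimation in Gaussian white noise. {\it Theory Probab. Appl.} {\bf 35}, 454--466.

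LEPSKI, O.V. (1991). Asymptotically minimax adaptive estimation I: upper bounds. Optimally adaptive estimates. {\it Theory Probab. Appl.} {\bf 36}, 682--697.

LEPSKI, O.V. (2018). A new approach to estimator selection. {\it Bernoulli} {\bf 24}, 2776--2810.

LEPSKI, O.V. (2022). Theory of adaptive estimation. In {\it Proc. Int. Cong. Math. 2022}, Vol.~7, 5478--5498. EMS Press.

MASSART, P. (2007). {\it Concentration Inequalities and Model Selection}. Lecture Notes in Mathematics {\bf 1896}. Springer, Berlin.

SHAMOV, A. (2016). On Gaussian multiplicative chaos. {\it J. Funct. Anal.} {\bf 270}, 3224--3261.

STRASSER, H. (1985). {\it Mathematical Theory of Statistics}. De Gruyter, Berlin.
}

\end{document}
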